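\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,a4wide}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\F}{\mathbb F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\rs}{\rightsquigarrow}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Hard edge universality for product Wishart matrices\\ with entries of finite variance}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Let $X_{r,s}$ be a product of $r$ independent random matrices and the inverses of $s$ others. For complex Gaussian entries, Forrester showed that the hard edge limit of $X_{r,s}^*X_{r,s}$ is the Meijer G-kernel process of Kuijlaars and Zhang. We prove that the same limit holds for i.i.d.\ complex entries of unit variance whose law is not supported on a line. No higher moment, density, symmetry or circularity is assumed, and only the inverted factors need to be centred. Both the smallest eigenvalues and all correlation measures converge. The corresponding statement is proved for real entries, and also for independent, non-identically distributed entries with $2+\epsilon$ moments. For a single matrix, the result removes the high moment, centring and circularity assumptions from the Tao--Vu limit theorem for the least singular value.
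\end{abstract}

\section{Introduction}

Let $X$ be an $(N+\nu)\times N$ matrix with independent entries of unit variance, where $\nu\ge0$ is fixed. For standard Gaussian entries $X^*X$ is a Wishart matrix. Its smallest eigenvalues are of order $1/N$, and their limit on this scale, the hard edge limit, is in the complex case the determinantal process with the Bessel kernel.

The determinantal structure survives when $X$ is replaced by a product $G_r\cdots G_1$ of independent standard complex Gaussian matrices \cite{AKW,AIK}. Suppose $G_j$ has size $n_j\times n_{j-1}$, where $n_j=N+\nu_j$, $\nu_0=0$, and $\nu_1,\dots,\nu_r\ge0$ are fixed integers. Kuijlaars and Zhang \cite[Thm.~5.3]{KZ} proved that, once the eigenvalues are multiplied by $N$, the correlation kernel converges locally uniformly on $(0,\infty)^2$ to
\begin{equation}\label{K}
K^r_{\rm hard}(x,y)=\int_0^1
G^{1,0}_{0,r+1}\Big({-\atop -\nu_0,-\nu_1,\dots,-\nu_r}\Big|\,tx\Big)\,
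G^{r,0}_{0,r+1}\Big({-\atop \nu_1,\dots,\nu_r,\nu_0}\Big|\,ty\Big)\,dt ,
\end{equation}
where $G^{m,n}_{p,q}$ is the Meijer G-function. Forrester \cite{Fo} multiplied on the right by the inverse of a product of $s$ further complex Gaussian matrices, and found the same limit with $N^{s+1}$ in place of $N$. Kuijlaars and Stivigny \cite{KS} conjectured that (\ref{K}) has a universal character. It has been obtained for products containing a truncated unitary matrix \cite{KS}, for Gaussian products with a source \cite{FL}, and for various P\'olya ensembles \cite{FLi}. All these results rest on exact formulas for the eigenvalue density.

For non-Gaussian independent entries the basic result concerns one matrix. Tao and Vu \cite{TV} proved that the smallest singular values have the Gaussian limit law if the entries $\xi$ are centred, satisfy $\E|\xi|^{C_0}<\infty$ for a large constant $C_0$, and in the complex case satisfy $\E\xi^2=0$. There are versions for sparse matrices \cite{CL} and, on a different scale, for L\'evy matrices \cite{Lo}. With only a finite variance the order of magnitude of the small singular values is known \cite{RT,Ta,FP}, but to our knowledge their limit law is not. For the product of one random and one deterministic matrix, the lower tail of the least singular value is studied in \cite{LP,Ha}. The complex eigenvalues of products and ratios, which pose a different problem, are treated in \cite{KOV,Vi}. We know of no earlier result giving (\ref{K}) with $r\ge2$ for non-Gaussian independent entries.

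In this paper we prove such a result under a second moment assumption. We also allow the inverses to stand anywhere in the product. Fix $r\ge1$ and set
\begin{equation}\label{X}
X_{r,s}=Y_r^{-1}X_r\,Y_{r-1}^{-1}\cdots Y_1^{-1}X_1\,Y_0^{-1}.
\end{equation}
Here $X_j$ has size $n_j\times n_{j-1}$. The $n_j\times n_j$ matrix $Y_j$ is a product of $s_j\ge0$ random matrices whose dimensions exceed $n_j$ by fixed non-negative integers, an empty product being the identity, and $s=s_0+\dots+s_r$. The model of \cite{Fo} has $s_0=s$. All entries of the $r+s$ factors are independent, take values in $\F=\mathbb R$ or $\mathbb C$, and satisfy $\E|\xi-\E\xi|^2=1$. We assume one of the following.
\begin{itemize}
\item[(H1)] Within each factor the entries are identically distributed, with a law that may depend on the factor but not on $N$. The factors of the $Y_j$ have mean zero. If $\F=\mathbb C$, none of the laws is supported on a straight line.
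\item[(H2)] The laws may depend on the position and on $N$. They have mean zero and satisfy $\E|\xi|^{2+\epsilon}\le C$ for fixed $\epsilon,C>0$. If $\F=\mathbb C$, then $|\E\xi^2|\le\tau$ for a fixed $\tau<1$.
\end{itemize}

Our main result is Theorem \ref{T} of Section \ref{S52}. It says that under either hypothesis the eigenvalues $\lambda_1\le\lambda_2\le\cdots$ of $N^{s+1}X_{r,s}^*X_{r,s}$ converge, in distribution and in the sense of correlation measures, to a point process that depends only on $\F$ and $\nu_1,\dots,\nu_r$. For $\F=\mathbb C$ this gives
\begin{equation}\label{main}
\lim_{N\to\infty}\E\sum_{i_1,\dots,i_\ell\ {\rm distinct}}f(\lambda_{i_1},\dots,\lambda_{i_\ell})
=\int_{(0,\infty)^\ell}f(x)\det[K^r_{\rm hard}(x_i,x_j)]_{i,j=1}^\ell\,dx
\end{equation}
for every continuous $f$ of compact support in $[0,\infty)^\ell$.

The proof starts from the idea of \cite{TV}: pass to a matrix of bounded size and apply the central limit theorem there. To make this compatible with products, we use the map $\F^n/L\to\F^{n'}/XL$ that a matrix $X$ induces modulo a subspace $L$ of bounded codimension. Such maps compose. In \cite{TV} $L$ is a coordinate subspace, whereas here it is dictated by the preceding factors, and the main work is to show that the induced map is still asymptotically Gaussian. We use neither local laws nor bounds on operator norms.

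Section 2 contains estimates for the null space and the pseudo-inverse of a wide random matrix. Section 3 gives their asymptotics in a prescribed direction. In Section 4 a single factor is reduced to a Gaussian matrix of fixed size. In Section 5 the factors are combined, the hard edge limit is derived, and the hypotheses are discussed.

\section{The null space and the pseudo-inverse}

\subsection{Notation and quadratic forms}

We write $\|\cdot\|$, $\|\cdot\|_2$, $\|\cdot\|_1$ for the operator, Hilbert--Schmidt and trace norms, and $B^+$ for the Moore--Penrose inverse. In every dimension $e$ is the row $(1,\dots,1)$ and $u=e^T/\|e\|$. For random quantities depending on $n$ and $k$,
\[
V\rs c\quad\text{means}\quad
\lim_{k\to\infty}\limsup_{n\to\infty}\PP(\|V-c\|>\varepsilon)=0\ \text{ for all }\varepsilon>0 .
\]

In this section $a_1,a_2,\dots$ are rows of length $n$, with $n$ large. Their entries $\xi$ are independent, with a common mean $\mu$ and unit variance, and satisfy
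\[
\E\big[|\xi-\mu|^2;\,|\xi-\mu|>L\big]\le\eta(L)^2,\qquad \lim_{L\to\infty}\eta(L)=0 .
\]
If $\F=\mathbb C$ we also assume $|\E(\xi-\mu)^2|\le\tau<1$. Every factor under (H1) or (H2) is of this kind. All estimates are uniform over arrays with given $\mu,\eta,\tau$.

Let $x=a_i-\mu e$ be a centred row. For deterministic $M$ and $L\ge1$,
\begin{equation}\label{qf}
\E|xMx^*-\Tr M|+\E|xMx^T-\E\,xMx^T|\le C\eta(L)\|M\|_1+CL\|M\|_2 .
\end{equation}
To see this write $x=x'+x''$, where $x'$ is obtained by truncating the entries at $L$ and recentring. For unit vectors $v$ we have $\E|x'v|^2\le1$, $\E|x'v|^4\le CL^2$ and $\E|x''v|^2\le\eta(L)^2$. By the singular value decomposition of $M$, the terms involving $x''$ contribute $O(\eta(L)\|M\|_1)$. The forms in $x'$ have variance $O(L^2\|M\|_2^2)$. The same splitting shows that the variables $|xv|^2$, $\|v\|=1$, are uniformly integrable. So are their convex combinations $\|xM\|^2$, $\|M\|_2=1$.

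Let $B_j$ be the $(n-j)\times n$ matrix with rows $a_1,\dots,a_{n-j}$. Let $P_j$ be the orthogonal projection onto $\ker B_j$, and $\cR_j$ the event that $B_j$ has rank $n-j$. For $K\ge k$, on $\cR_k$ we have $B_KB_k^+=[I,0]$ and therefore
\begin{equation}\label{split}
B_k^+=P_KB_k^++[B_K^+,\,0].
\end{equation}

To deal with the mean, put $h=\lfloor n/4\rfloor$, $J=n-h$ and $\zeta=h^{-1}\sum_{i\le h}a_i-\mu e$. The weak law of large numbers for uniformly integrable summands gives $\|\zeta\|\to2$ in probability. Since $\mu eP_J=-\zeta P_J$, the event
\[
\cE=\{\|\mu eP_J\|\le3\}
\]
has probability $1-o(1)$, and it is certain if $\mu=0$. Let $j\le J$. On $\cR_j$, for any matrix $M$,
\begin{equation}\label{mean}
\|\mu eB_j^+M\|\le h^{-1/2}\|M\|+\|\zeta\|\,\|B_j^+M\| .
\end{equation}
On $\cR_j\cap\cE$ we have $\|\mu eP_j\|\le3$. So by (\ref{qf}), conditionally on $B_j$, the next row $a=a_{n-j+1}$ satisfies
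\begin{equation}\label{lln}
\|aP_j\|^2/j\to1\quad\text{in probability as }j\to\infty,\text{ uniformly in $n$ and $B_j$.}
\end{equation}

\subsection{Contraction of the null space}

We expose the rows one at a time, as is customary for random determinants \cite{NV1}. With $a=a_{n-j+1}$,
\[
P_{j-1}=P_j-ww^*,\qquad w=P_ja^*/\|aP_j\|,
\]
where $w=0$ if $aP_j=0$. Given a vector $q$, let $v_j$ be a unit vector in the range of $P_j$ with $P_jq=\|P_jq\|v_j$. Then
\begin{equation}\label{rec}
\|P_{j-1}q\|^2=(1-t_j)\|P_jq\|^2,\qquad t_j=|w^*v_j|^2=\frac{|av_j|^2}{\|aP_j\|^2}.
\end{equation}

\begin{prop}\label{P1}
Let $p\ge1$ and $0<\delta<1$. For deterministic $q$ and $1\le j\le J$,
\begin{equation}\label{contr}
\E\big[\|P_jq\|^{2p}\,1_{\cR_j\cap\cE}\,\big|\,B_J\big]\le C(j/n)^{p(1-\delta)}\|P_Jq\|^{2p}.
\end{equation}
Consequently, for $\|q\|=1$ and $1\le j\le n$,
\begin{equation}\label{deloc}
\PP\big(\|P_jq\|^2>jn^{\delta-1},\ \cR_j\cap\cE\big)\le Cn^{-p}.
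\end{equation}
\end{prop}

\begin{proof}
Condition on $B_j$, on the event $\cR_j\cap\cE$. As $|\mu ev_j|\le3$, the variables $|av_j|^2$ are uniformly integrable, and their mean is at least $1$. By (\ref{lln}) there are $L$ and $j_0$ such that $\E\min(jt_j,L)\ge1-\delta/2$ for $j\ge j_0$. After increasing $j_0$,
\[
\E(1-t_j)^p\le\E\big(1-\min(t_j,L/j)\big)^p\le1-\frac{p(1-\delta)}{j}.
\]
Multiplying these bounds, and using $t_j\ge0$ for $j<j_0$, gives (\ref{contr}). For $j\le J$, (\ref{deloc}) follows from Markov's inequality and (\ref{contr}) with $(2p/\delta,\delta/2)$ in place of $(p,\delta)$. For $j>J$ it is trivial.
\end{proof}

In particular the event $\cD_j=\{\max_i(P_j)_{ii}\le jn^{-3/4}\}$ satisfies, for every $p$,
\begin{equation}\label{Dj}
\PP\big((\cR_j\cap\cE)\setminus\cD_j\big)\le Cn^{-p}.
\end{equation}
A second contraction explains why circularity of complex entries is not needed.

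\begin{prop}\label{P2}
Let $\F=\mathbb C$, let $\Theta$ be a deterministic diagonal matrix with $\|\Theta\|\le1$, and fix $k$. Then $\E[\|P_k^T\Theta P_k\|_2^2;\,\cR_k\cap\cE]\to0$ as $n\to\infty$.
\end{prop}

\begin{proof}
Let $j\le J$ and condition on $B_j$, on $\cR_j\cap\cE$. Put $S=P_j^T\Theta P_j$ and $\sigma_j=\|S\|_2^2$. Since $S$ is symmetric,
\[
0\le\sigma_j-\sigma_{j-1}=2\|Sw\|^2-|w^TSw|^2
=\frac{2\|Sa^*\|^2}{\|aP_j\|^2}-\frac{|\bar aSa^*|^2}{\|aP_j\|^4}.
\]
Suppose $\sigma_j>0$ and write $a=x+\mu e$. The variables $\|Sa^*\|^2/\sigma_j$ are uniformly integrable with mean at least $1$. Also $|\E\,\bar xSx^*|\le\tau\|S\|_1$ and $\|S\|_1\le\sqrt{j\sigma_j}$, while the terms of $\bar aSa^*$ involving $\mu$ are $O(\sqrt{\sigma_j})$ in $L^1$. By (\ref{qf}), therefore, $|\bar aSa^*|\le(\tau+o_\PP(1))\sqrt{j\sigma_j}$ as $j\to\infty$. Together with (\ref{lln}) this gives
\[
\frac{j(\sigma_j-\sigma_{j-1})}{\sigma_j}\ge\frac{2\|Sa^*\|^2}{\sigma_j}-\tau^2-o_\PP(1).
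\]
The left side is non-negative, so its mean is at least $2-\tau^2-o(1)$. Fix $1<\gamma<2-\tau^2$. For large $j$ we get $\E[\sigma_{j-1}|B_j]\le(1-\gamma/j)\sigma_j$. As $\sigma_J\le n$, the expectation in the statement is $O(n^{1-\gamma})$.
\end{proof}

\subsection{The pseudo-inverse}

On the event $\cD_j$ a small ball estimate holds down to a polynomially small scale, even for discrete entries.

\begin{prop}\label{P3}
Let $p\ge1$, $2p\le j\le n$ and $\kappa\ge n^{-1/2}$. On $\cR_j\cap\cD_j$,
\[
\PP\big(\|a_{n-j+1}P_j\|^2\le\kappa j\,\big|\,B_j\big)\le C_p\,\kappa^p .
\]
\end{prop}

\begin{proof}
For $z\in\F$ the variance of $\re(z\xi)$ is at least a constant times $|z|^2$. Taylor's formula and uniform integrability give $c>0$ such that $|\E\exp(i\re z\xi)|\le\exp(-c|z|^2)$ for $|z|\le c$. Let $g$ be a standard Gaussian vector in the range of $P_j$, regarded as a real Euclidean space, and put $\beta=1/(\kappa j)$. Then
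\[
\exp(-\beta\|aP_j\|^2)=\E_g\exp\big(i\sqrt{2\beta}\,\re(ag)\big).
\]
On $\cD_j$ each coordinate of $\sqrt{2\beta}\,g$ has variance at most $4n^{-1/4}$. So all coordinates have modulus at most $c$, except with probability $O(n^{-p})$. Averaging first over $a$, we obtain
\[
\E_a\exp(-\beta\|aP_j\|^2)\le\E_g\exp(-2c\beta\|g\|^2)+Cn^{-p}
\le\Big(1+\frac{4c}{\kappa j}\Big)^{-j/2}+Cn^{-p}.
\]
The first term on the right decreases with $j$, and is $O(\kappa^p)$ at $j=2p$. Markov's inequality completes the proof.
\end{proof}

For $k\le n/2$, let $d_i$ be the distance from the $i$-th row of $B_k$ to the span of its other rows. On $\cR_k$ the $i$-th column of $B_k^+$ has norm $1/d_i$, which gives the negative second moment identity $\|B_k^+\|_2^2=\sum_id_i^{-2}$ of \cite{TVK}. Let $\cE'$ be defined as $\cE$, but from the rows $a_{h+1},\dots,a_{2h}$, and set
\[
\Omega_k=\cE\cap\cE'\cap\{\min_id_i^2>k/\sqrt n\}\subset\cR_k .
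\]

\begin{prop}\label{P4}
For $p\ge1$ and $4p+4\le k\le n/2$,
\begin{equation}\label{neg}
\PP\big((\cE\cap\cE')\setminus\Omega_k\big)\le C_pn^{-p},\qquad
\E\big[(k/d_i^2)^p;\,\Omega_k\big]\le C_p .
\end{equation}
Moreover
\begin{equation}\label{HS}
\frac kn\|B_k^+\|_2^2\rs1,\qquad \frac kn\|B_k^+\|^2\rs0 .
\end{equation}
\end{prop}

\begin{proof}
By (\ref{Dj}) and Proposition \ref{P3}, for $j>k$ and $\kappa\ge n^{-1/2}$,
\begin{equation}\label{sb}
\PP\big(\|a_{n-j+1}P_j\|^2\le\kappa j,\ \cR_j\cap\cE\big)\le C\kappa^{2p+2}.
\end{equation}
Taking $\kappa=n^{-1/2}$ and summing over $j$ gives $\PP(\cE\setminus\cR_k)\le Cn^{-p}$. Given $i$, reorder the rows of $B_k$ so that row $i$ comes last, and one of the two blocks of $h$ rows that does not contain it comes first. Then (\ref{sb}) with $j=k+1$ gives
\[
\PP(d_i^2\le\kappa k,\ \cR_k\cap\cE\cap\cE')\le C\kappa^{2p+2},\qquad\kappa\ge n^{-1/2}.
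\]
A union bound and an integration in $\kappa$ yield (\ref{neg}).

The same reordering and (\ref{lln}) show that $k/d_i^2\rs1$, uniformly in $i$. By (\ref{neg}) with $p=2$, the quantity $\E[|k/d_i^2-1|;\Omega_k]$ then tends to zero in the same iterated limit. Summing over $i$ proves the first part of (\ref{HS}).

For the second part let $T=(B_kB_k^*)^{-1}$, and let $T^{(i)}$ be the same matrix formed without row $i$. The Schur complement formula gives $\Tr T-\Tr T^{(i)}=(T^2)_{ii}/T_{ii}$. Hence
\[
\|B_k^+\|^4\le\Tr T^2=\Tr T\sum_id_i^{-2}\Delta_i,\qquad
\Delta_i=1-\frac{\Tr T^{(i)}}{\Tr T}\in[0,1].
\]
The first part of (\ref{HS}), for $k$ and $k+1$, gives $\Delta_i\rs0$ uniformly in $i$. By (\ref{neg}) and the Cauchy--Schwarz inequality $\frac kn\sum_id_i^{-2}\Delta_i\rs0$, and the claim follows.
\end{proof}

Although $\|B_k^+\|$ is of order $\sqrt n$ for fixed $k$, the matrix $B_k^+$ is much smaller in any prescribed direction.

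\begin{prop}\label{P5}
Let $\delta>0$ and $p\ge1$, and fix $k$ sufficiently large in terms of them. For deterministic unit vectors $q,q'$, the event that $\cR_k$ holds and
\[
\|q^*B_k^+\|+\|B_k^+q'\|\le n^\delta
\]
has probability $1-o(1)$. If $\mu=0$ it has probability $1-O(n^{-p})$.
\end{prop}

\begin{proof}
Since $\delta$ is arbitrary, it suffices to obtain the bound $Cn^{3\delta/2}$. Choose a bounded number of integers $k=j_0<j_1<\dots<j_b=\lfloor n/2\rfloor$ with $j_{l+1}\le n^\delta j_l$. By (\ref{deloc}), and by (\ref{neg}) with a large exponent, with the stated probability $\cR_k$ holds and
\[
\|P_{j_l}q\|^2\le j_ln^{\delta-1},\qquad\|B_{j_l}^+\|_2^2\le n^{1+\delta}/j_l\qquad(0\le l\le b).
\]
Iterating (\ref{split}) gives
\[
\|q^*B_k^+\|\le\sum_{l<b}\|P_{j_{l+1}}q\|\,\|B_{j_l}^+\|+\|B_{j_b}^+\|\le Cn^{3\delta/2}.
\]
Next let $V$ consist of the first $n-2k$ columns of $B_k$, and let $P'=I-VV^+$. The matrix $V^*$ has the form $B_k$ with $n-k$ in place of $n$. So with the stated probability $\|P'q'\|^2\le Cn^{\delta-1}$ and $\|V^+q'\|\le Cn^{3\delta/2}$. Now
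\[
B_k^+q'=B_k^+P'q'+(B_k^+V)V^+q',
\]
and $\|B_k^+V\|\le1$ because $B_k^+V$ is a submatrix of the projection $B_k^+B_k$.
\end{proof}

\section{Isotropy}

For Gaussian entries rotation invariance shows that $\|P_kq\|^2$ is close to $k/n$ for every unit vector $q$. We need the same conclusion in general. For symmetric laws one can average over signs, as in \cite{NV2,Ha}. Under (H1) we have only permutations, and these fix $u$. That direction will be controlled by Propositions \ref{P1} and \ref{P5}. We begin with a Khintchine inequality for permutations.

\begin{prop}\label{P6}
Let $W$ be a random matrix with exchangeable rows $w_1,\dots,w_n$, let $A$ be deterministic with $n$ columns, and let $p\ge2$. Then
\[
\E\|A(I-uu^*)W\|_2^p\le C_p\|A\|_2^p\;\E\|w_1\|^p .
\]
\end{prop}

\begin{proof}
With $A_i$ the columns of $A$,
\[
A(I-uu^*)W=\frac1n\sum_{i<l}(A_i-A_l)(w_i-w_l).
\]
Sort the pairs into $n$ classes according to $i+l$ modulo $n$. The pairs in a class are disjoint, so by exchangeability we may attach independent random signs to their terms. By the Khintchine--Kahane and Minkowski inequalities, the sum over a class has $L^p$ norm at most
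\[
C_p\Big(\sum\|A_i-A_l\|^2\Big)^{1/2}(\E\|w_1\|^p)^{1/p}\le2C_p\|A\|_2(\E\|w_1\|^p)^{1/p}.
\]
Averaging over the classes gives the result.
\end{proof}

\begin{prop}\label{P7}
Let $q$ be a deterministic unit vector. Assume either that the entries satisfy {\rm(H2)}, or that they are i.i.d.\ as in {\rm(H1)} and $|u^*q|=O(n^{-\alpha})$ for some $\alpha>0$. Then
\begin{equation}\label{iso}
\frac nk\|P_kq\|^2\rs1,\qquad\|q^*B_k^+\|\rs0 .
\end{equation}
Under {\rm(H2)} we have in addition, for $p\ge2$ and fixed $k\ge4p+4$, uniformly in $q$,
\begin{equation}\label{isomom}
\E\big[\|q^*B_k^+\|^p;\,\Omega_k\big]\le C .
\end{equation}
\end{prop}

\begin{proof}
\emph{The i.i.d.\ case.} By (\ref{deloc}) and Proposition \ref{P5} with $\delta<\alpha$, the component of $q$ along $u$ is negligible in both parts of (\ref{iso}). So assume $u^*q=0$. Proposition \ref{P6} applied to $W=B_k^+/\|B_k^+\|_2$ gives $\E\|q^*W\|^2\le C/n$. With (\ref{HS}) this proves the second part.

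For the first part write $B_k=[b,B']$, where $b$ is the first column. When $B'$ has full row rank, the Sherman--Morrison formula gives
\[
(P_k)_{11}=\big(1+\|B'^+b\|^2\big)^{-1}.
\]
The matrix $B'$ is independent of $b$ and obeys (\ref{HS}). By (\ref{qf}), then, $\frac kn\|B'^+(b-\mu e^T)\|^2\rs1$. The vector $\mu e^T$ differs from the average of the columns of $B'$ by a vector $\zeta'$ with $\E\|\zeta'\|^2\le1$. Hence $\|B'^+\mu e^T\|\le1+\|\zeta'\|\|B'^+\|$, which is negligible by (\ref{HS}). Thus the matrix $M=\frac nkP_k1_{\cR_k}$ satisfies $M_{11}\rs1$.

The law of $M$ is invariant under conjugation by permutations, and $\Tr M\le n$, $\|M\|_2^2\le n^2/k$. Therefore $\E M_{11}\le1$ and $\E|M_{12}|^2\le2/k$. The first bound gives $\E|M_{11}-1|\le2\E(1-M_{11})_+$, so $\sum_i|q_i|^2M_{ii}\rs1$. For the off-diagonal part,
\[
\E\Big|\sum_{i\ne l}\bar q_iq_lM_{il}\Big|^2=\sum_{i\ne l,\ i'\ne l'}\bar q_iq_lq_{i'}\bar q_{l'}\,\E\big[M_{il}\overline{M_{i'l'}}\big].
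\]
The expectation on the right depends only on the pattern of coincidences among the four indices, and has modulus at most $2/k$. By inclusion--exclusion, the sum of the coefficients over one pattern is a fixed linear combination of products of sums $\sum_iq_i^c\bar q_i^{c'}$ with $c+c'\ge1$. Each such sum has modulus at most $1$, since $\sum q_i=0$ and $\|q\|=1$. The whole expression is therefore $O(1/k)$, and $q^*Mq\rs1$.

\medskip
\emph{The case {\rm(H2)}.} We may take $\epsilon\le2$. Condition on $B_j$, on $\cR_j\cap\cD_j$. In (\ref{rec}) put $y=|av_j|^2$ and $z=\|aP_j\|^2/j$, so that $jt_j=y/z$. We have $\E y=1$ and, by the Marcinkiewicz--Zygmund inequality, $\E y^{1+\epsilon/2}\le C$. Taking $L=j^{1/4}$ in (\ref{qf}) gives $\E|z-1|\le Cj^{-\epsilon/8}$. By H\"older's inequality there is $0<c\le\epsilon/4$ with $\E[y\min(1,|z-1|)]\le Cj^{-2c}$. Splitting according to whether $z>j^{-c}$, and using Proposition \ref{P3}, we get for large $j$
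\[
\E|jt_j-y|\le j^c\,\E[y\min(1,|z-1|)]+j\,\PP(z\le j^{-c})\le Cj^{-c}.
\]
Since $t_j\le1$, we also have $t_j^2\le2(y/j)^{1+\epsilon/2}+2|t_j-y/j|$. Hence
\begin{equation}\label{drift}
\big|\E[t_j|B_j]-1/j\big|+\E[t_j^2|B_j]\le Cj^{-1-c}\qquad\text{on }\cR_j\cap\cD_j .
\end{equation}
By (\ref{Dj}) and (\ref{neg}), these events hold for all $j\ge k$ with probability $1-o(1)$. Stop at their first failure. The errors in (\ref{drift}) are summable, so Markov's inequality and the orthogonality of martingale increments give $\sum_{j=k+1}^nt_j^2\rs0$ and $\sum_{j=k+1}^n(t_j-1/j)\rs0$. As $\|P_kq\|^2=\prod_{j=k+1}^n(1-t_j)$, the first part of (\ref{iso}) follows. From (\ref{drift}) we also get $\E[(1-t_j)^p|B_j]\le1-p/j+Cj^{-1-c}$. With (\ref{Dj}) this gives, for fixed $k$,
\begin{equation}\label{sharp}
\E\big[\|P_kq\|^{2p};\,\cR_k\big]\le Cn^{-p}.
\end{equation}

Now append to $B_k$ an independent standard Gaussian column $g$. Let $\tilde P$ be the projection onto the kernel of $[B_k,g]$, and let $\tilde q=(q,0)$. On $\cR_k$ this kernel is the orthogonal sum of $\ker B_k\oplus0$ and the line through $(-B_k^+g,1)$, so
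\[
|q^*B_k^+g|^2=\big(\|\tilde P\tilde q\|^2-\|P_kq\|^2\big)\big(1+\|B_k^+g\|^2\big).
\]
The first part of (\ref{iso}) for both matrices, together with (\ref{HS}), gives $q^*B_k^+g\rs0$. Given $B_k$ this variable is Gaussian with variance $\|q^*B_k^+\|^2$, so the second part of (\ref{iso}) follows. Finally, (\ref{isomom}) follows from the same identity by the Cauchy--Schwarz inequality, using (\ref{sharp}) for $\tilde P$ and (\ref{neg}) for the second factor.
\end{proof}

\section{Reduction to a Gaussian matrix of fixed size}

A matrix with orthonormal rows will be called a frame. A \emph{reduction} of a matrix $X$ is a triple $(Q,Z,Q')$, with $Q$ and $Q'$ frames, such that
\[
Q'X=ZQ\quad\text{and}\quad X\text{ maps }\ker Q\text{ bijectively onto }\ker Q' .
\]
Thus $Z=Q'XQ^*$ is the matrix of the induced map between the quotient spaces. If also $(Q',Z',Q'')$ is a reduction of $X'$, then $(Q,Z'Z,Q'')$ is a reduction of $X'X$. For any reduction, $\min\{\|Xv\|:Qv=z\}=\|Zz\|$. If $Z$ is injective then so is $X$, and this identity becomes
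\begin{equation}\label{corner}
Q(X^*X)^{-1}Q^*=(Z^*Z)^{-1}.
\end{equation}
A standard Gaussian matrix will mean one over $\F$ whose entries have unit variance.

\begin{prop}\label{P8}
Fix integers $d$ and $m\ge1$ with $m+d\ge1$. Let $X$ be an $(n+d)\times n$ matrix with entries as in {\rm(H1)} (of any mean) or {\rm(H2)}, and let $Q$ be a deterministic $m\times n$ frame. Under {\rm(H1)} assume $\|Qu\|=O(n^{-\alpha})$, where $0<\alpha\le1/2$.

With probability tending to one, $X$ is injective on $\ker Q$. On this event choose $Q'$ uniformly among the frames with kernel $X\ker Q$, and put $Z=Q'XQ^*$. Then $Z$ converges in distribution to an $(m+d)\times m$ standard Gaussian matrix. Under {\rm(H1)}, moreover, $\|Q'u\|=O_\PP(n^{-\alpha/2})$.
\end{prop}

\begin{proof}
Take $k$ large and $K=k^3$. Let $B=B_k$ consist of the first $n-k$ rows of $X$, and $R$ of the other $k+d$ rows. We work on $\cR_k\cap\cE$, which has probability $1-o(1)$. Choose, as functions of $B$, matrices $U$ and $U'$ such that the columns of $U$ and of $[U,U']$ are orthonormal bases of $\ker B$ and $\ker B_K$ respectively. Put
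\[
G=RU,\qquad G'=RU',\qquad D=\sqrt{k/n}\;U'^*B^+ .
\]

\emph{Step 1: the central limit theorem.} Fix $k$ and condition on $B$. The following hold in probability as $n\to\infty$. The largest row norm of $[U,U']$ tends to zero, by (\ref{Dj}). The mean $\mu e[U,U']$ of a row of $[G,G']$ tends to zero, by (\ref{contr}) with $q=(\mu e)^*$. If $\F=\mathbb C$, the pseudo-covariance of such a row is $[U,U']^T\Theta[U,U']$ with $\Theta$ deterministic and diagonal, and it tends to zero by Proposition \ref{P2}. The rows are independent and have identity covariance. By Lindeberg's theorem, the conditional law of $[G,G']$ converges in probability to that of a $(k+d)\times K$ standard Gaussian matrix.

\emph{Step 2: the error terms.} Since $U^*B^+=0$, (\ref{split}) gives
\[
\sqrt{k/n}\,RB^+=G'D+E,\qquad E=\sqrt{k/n}\,R\,[B_K^+,0].
\]
By (\ref{mean}),
\[
\E\big[\|E\|_2^2\,\big|\,B\big]\le(k+d)\frac kn\Big((1+2\|\zeta\|^2)\|B_K^+\|_2^2+\frac2h\Big),
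\]
and by (\ref{HS}) this is of order $k^2/K=1/k$. Also $\|D\|_2^2=\frac kn(\|B^+\|_2^2-\|B_K^+\|_2^2)$. Write the polar decomposition
\[
\sqrt{n/k}\;QU=SQ_0,
\]
where $S=(\frac nkQP_kQ^*)^{1/2}$ and $Q_0$ is an $m\times k$ frame. Apply Proposition \ref{P7} to finitely many vectors $q=Q^*z$ and polarize. Together with (\ref{HS}) we obtain
\begin{equation}\label{errs}
E\rs0,\qquad\|D\|_2\rs1,\qquad\|D\|\rs0,\qquad S\rs I,\qquad QB^+\rs0 .
\end{equation}

\emph{Step 3: reduction of $G$.} When $G$ is injective on $\ker Q_0$, choose $Q_0'$ uniformly among the frames with kernel $G\ker Q_0$, and put
\[
Z_0=Q_0'GQ_0^*,\qquad\Sigma=(Q_0'G')DD^*(Q_0'G')^* .
\]
Suppose for a moment that $[G,G']$ is exactly standard Gaussian and independent of $B$. Then the injectivity holds almost surely. Given $B$, the matrices $G(I-Q_0^*Q_0)$, $GQ_0^*$ and $G'$ are independent, and $Q_0'$ involves only the first of them. Hence $Z_0$ and $Q_0'G'$ are standard Gaussian. So $\Sigma$ has conditional mean $\|D\|_2^2I$, its entries have conditional variance $O(\|D\|^2\|D\|_2^2)$, and $\Sigma\rs I$.

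We transfer this to the actual $[G,G']$. For fixed $k$ the pair $(Q_0,DD^*)$ has fixed size and is tight. The law of $(Z_0,\Sigma)$ given $(Q_0,DD^*,G,G')$ depends continuously on these data, on the open set where $G$ is injective on $\ker Q_0$. Step 1 and the continuous mapping theorem, applied along subsequences, now give three conclusions. The injectivity holds with probability $1-o(1)$; for each large $k$, $Z_0$ converges to a standard Gaussian matrix; and $\Sigma\rs I$.

\emph{Step 4: lifting the reduction to $X$.} When $S$ is invertible, define the $(m+d)\times(n+d)$ matrix
\[
F=\Big[\,Z_0S^{-1}QB^+-\sqrt{k/n}\,Q_0'RB^+,\quad\sqrt{k/n}\,Q_0'\,\Big].
\]
Using $B^+B=I-UU^*$ and $\sqrt{k/n}\,Q_0'G=\sqrt{k/n}\,Z_0Q_0=Z_0S^{-1}QU$, we find
\[
FX=Z_0S^{-1}Q(I-UU^*)+\sqrt{k/n}\,Q_0'GU^*=Z_0S^{-1}Q .
\]
By (\ref{errs}) we have $F+[Q_0'G'D,0]\rs0$, so $FF^*\rs I$ by Step 3. If $Xv=0$ and $Qv=0$, then $v=Uz$ with $Gz=0$ and $Q_0z=0$, whence $v=0$. Counting dimensions, we conclude that
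\[
\big(Q,\ (FF^*)^{-1/2}Z_0S^{-1},\ (FF^*)^{-1/2}F\big)
\]
is a reduction of $X$, outside an event whose probability vanishes in the iterated limit. Multiplying its last two members on the left by an independent Haar orthogonal or unitary matrix produces $(Z,Q')$, and leaves the Gaussian law invariant. The law of $Z$ does not involve $k$. Letting $n\to\infty$ and then $k\to\infty$ proves the first two assertions.

\emph{Step 5: the direction $u$.} Assume (H1), fix a large $k$, and put $w=B^+u$. By Proposition \ref{P5}, $\|w\|=O_\PP(n^{\alpha/2})$. The coordinates of $w$ are exchangeable, so Proposition \ref{P6} applied to $w/\|w\|$ gives
\[
\|Qw\|\le\|Qu\|\|w\|+\|Q(I-uu^*)w\|=O_\PP(n^{-\alpha/2}).
\]
By the independence of $R$ and $w$, and by (\ref{mean}), $\|Rw\|=O_\PP(n^{\alpha/2})$. The definition of $F$ now shows that $\|Fu\|=O_\PP(n^{-\alpha/2})$ on the event $\|S^{-1}\|\le2$. Since $S\rs I$ and $FF^*\rs I$, the last assertion follows.
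\end{proof}

The proposition holds for every admissible sequence of frames. It is therefore uniform in $Q$, subject under (H1) to $\|Qu\|\le Cn^{-\alpha}$. So it may be applied conditionally to a random frame independent of $X$, provided under (H1) that $\|Qu\|=O_\PP(n^{-\alpha})$.

\section{Correlation functions}

\subsection{Corners and counting functions}

We return to the product (\ref{X}), under (H1) or (H2). Put $\hat Y_j=N^{-s_j/2}Y_j$ and $\hat X=N^{s/2}X_{r,s}$, so that $\lambda_1\le\dots\le\lambda_N$ are the eigenvalues of $N\hat X^*\hat X$. If some $Y_j$ is singular we set all $\lambda_i=\infty$. Let $Z^{(m)}=Z_r\cdots Z_1$, where the $Z_j$ are independent standard Gaussian matrices of size $(m+\nu_j)\times(m+\nu_{j-1})$.

\begin{prop}\label{P9}
With probability tending to one, all $Y_j$ are invertible and $\hat X$ is injective. If $m$ is fixed and $Q$ is an independent, uniformly distributed $m\times N$ frame, then
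\[
Q(\hat X^*\hat X)^{-1}Q^*\ \longrightarrow\ \big(Z^{(m)*}Z^{(m)}\big)^{-1}\quad\text{in distribution.}
\]
\end{prop}

\begin{proof}
First let $s=0$. We have $\|Qu\|=O_\PP(N^{-1/2})$. Apply Proposition \ref{P8} to $X_1,\dots,X_r$ in turn, each time conditionally on the past and starting from the frame produced by the previous step. The $r$ small matrices converge jointly to $Z_1,\dots,Z_r$. As $Z^{(m)}$ is almost surely injective, composing the reductions and using (\ref{corner}) proves the claim. Applied to the product $Y_j$, this case also shows that $Y_j$ is invertible with probability tending to one.

For general $s$, let $\tilde X$ be a factor of some $Y_j$, and $Q$ any frame of fixed height independent of it. The weak law of large numbers, applied to the columns of $Q\tilde X$, gives $N^{-1}Q\tilde X\tilde X^*Q^*\to I$ in probability. So $N^{-1/2}Q\tilde X=SQ'$, with $Q'$ a frame and $S\to I$ in probability. Since $\tilde X$ is centred, $\E\|Q\tilde Xu\|^2=O(1)$, and hence $\|Q'u\|=O_\PP(N^{-1/2})$. Iterating over the factors gives $Q\hat Y_j=S_jQ''$, where $S_j$ and $Q''$ have the same properties. Then $(Q,S_j^{-1},Q'')$ is a reduction of $\hat Y_j^{-1}$. Inserting these reductions into the chain does not change the limit.
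\end{proof}

For the correlation measures we also need moment bounds for $\mathcal N(t)=\#\{i:\lambda_i\le t\}$.

\begin{prop}\label{P10}
For every $t>0$ and $p\ge2$, $\sup_N\E\,\mathcal N(t)^p<\infty$.
\end{prop}

\begin{proof}
Let $M$ run through the partial products of $\hat X$, built up from the right, and let $j$ be the number of the matrices $X_i$ that $M$ contains. We construct a matrix $A$ and an integer $\rho$, independent of the factors not yet used, with the following properties. Here $\delta=1/(pr)$.
\begin{itemize}
\item[(a)] Whenever $M$ is defined, $\rank(I-\sqrt NAM)\le\rho$; and $\rho$ is bounded in $L^p$.
\item[(b)] $\|A\|_2$ is bounded in $L^p$.
\item[(c)] Under (H1), $\|Au\|$ has $L^p$ norm $O(N^{j\delta-1/p})$.
\end{itemize}
This suffices. Indeed, for $M=\hat X$ there is a subspace of dimension at least $\mathcal N(t)-\rho$ on which $v=A\sqrt N\hat Xv$ and $\|\sqrt N\hat Xv\|^2\le t\|v\|^2$. So $A$ has at least that many singular values $\ge t^{-1/2}$, and $\mathcal N(t)\le\rho+t\|A\|_2^2$.

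For $M=I$ take $A=N^{-1/2}I$ and $\rho=0$. In each further step we condition on $A$.

\emph{An inverse factor.} When $M$ becomes $\hat Y_j^{-1}M$, we multiply $A$ on the right by the factors $N^{-1/2}\tilde X$ of $\hat Y_j$ in turn, truncating each time as follows. By homogeneity take $\|A\|_2=1$. The columns $c_l$ of $N^{-1/2}A\tilde X$ are independent and centred, with $\sum_l\E\|c_l\|^2=O(1)$. The new $A$ has the columns $c_l'=c_l1_{\{\|c_l\|\le1\}}$, and we add to $\rho$ the number of columns changed. This number and $\sum_l\|c_l'\|^2$ are sums of independent variables in $[0,1]$ with bounded total mean, so all their moments are bounded. Moreover $\|\E c_l'\|\le\E\|c_l\|^2$. By the Marcinkiewicz--Zygmund inequality in Hilbert space, $\|\sum_lc_l'\|$ is bounded in $L^p$. Thus (a) and (b) persist, and (c) holds with the bound $O(N^{-1/2})$.

\emph{A direct factor.} When $M$ becomes $XM$, with $X=X_{j+1}$ of size $(n+d)\times n$, we replace $A$ by $AW$ and add $\rank(I-WX)$ to $\rho$. To define $W$, fix a large $k$.

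Under (H2) take $W=[B_k^+,0]1_{\Omega_k}$. Then $I-WX$ has rank $k$, except with probability $O(n^{-p})$, which gives (a). Property (b) follows from (\ref{isomom}), applied to each row of $A$, and Minkowski's inequality.

Under (H1), centring $X$ changes $\rank(I-WX)$ by at most one, so we may assume $\mu=0$. Let $V$ consist of $n+d-k$ columns of $X$, chosen uniformly at random, so that $V^*$ has the form $B_k$. Call $V$ good if $\Omega_k$ holds for $V^*$ and $\|V^+u\|+\|u^*V^+\|\le2n^\delta$. By Propositions \ref{P4} and \ref{P5} this fails with probability $O(n^{-p})$. If $V$ is good, let $W$ have the rows of $V^+$ in the chosen positions and zero rows elsewhere. Otherwise let $W=0$. For good $V$ we have $\rank(I-WX)\le k-d$, which gives (a). The rows $w_i$ of $W$ are exchangeable, because goodness does not depend on the order of the columns. They satisfy
\[
\E\|w_1\|^p\le C,\qquad\E|w_1u|^p\le n^{-1}\E\|Wu\|^p\le Cn^{p\delta-1},
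\]
the first bound by (\ref{neg}). Write $A=A(I-uu^*)+Auu^*$ and apply Proposition \ref{P6} to $W$ and to $Wu$. The $L^p$ norm of $\|AW\|_2$ is then $O(1+N^{(j+1)\delta-1/p})$, which is $O(1)$ as $j+1\le r$. The $L^p$ norm of $\|AWu\|$ is $O(N^{(j+1)\delta-1/p})$. This proves (b) and (c).
\end{proof}

\subsection{Hard edge limit}\label{S52}

It remains to recover the extreme eigenvalues of a matrix from its randomly rotated corners. This principle goes back to Olshanski and Vershik \cite{OV}. The argument below is a Gaussian version of the sampling lemma of \cite{TV}.

\begin{thm}\label{T}
There is a random sequence $0<\Lambda_1\le\Lambda_2\le\cdots$ of finite numbers tending to infinity, whose law depends only on $\F$ and $\nu_1,\dots,\nu_r$, with the following property. Let $X_{r,s}$ be given by {\rm(\ref{X})} and satisfy {\rm(H1)} or {\rm(H2)}. Let $\lambda_1\le\dots\le\lambda_N$ be the eigenvalues of $N^{s+1}X_{r,s}^*X_{r,s}$. Then for every $\ell\ge1$, as $N\to\infty$,
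\begin{equation}\label{T1}
(\lambda_1,\dots,\lambda_\ell)\longrightarrow(\Lambda_1,\dots,\Lambda_\ell)\quad\text{in distribution},
\end{equation}
and for every continuous $f$ of compact support in $[0,\infty)^\ell$,
\begin{equation}\label{T2}
\E\sum_{i_1,\dots,i_\ell\ {\rm distinct}}f(\lambda_{i_1},\dots,\lambda_{i_\ell})\longrightarrow
\E\sum_{i_1,\dots,i_\ell\ {\rm distinct}}f(\Lambda_{i_1},\dots,\Lambda_{i_\ell}).
\end{equation}
For $\F=\mathbb C$ the $\Lambda_i$ form the determinantal point process with kernel {\rm(\ref{K})}, so that {\rm(\ref{main})} holds.
\end{thm}

\begin{proof}
For a positive semi-definite matrix $H$, let $\theta(H)\in\ell^2$ be its decreasing sequence of eigenvalues, continued by zeros. Take $H=(N\hat X^*\hat X)^{-1}$, with $H=0$ when this is undefined. Let $\Gamma$ be an independent $m\times N$ standard Gaussian matrix. Then $\Gamma=(\Gamma\Gamma^*)^{1/2}Q$ with $Q$ a uniform frame, and $\Gamma\Gamma^*/N\to I$. By Proposition \ref{P9}, for fixed $m$,
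\begin{equation}\label{sk}
\frac1m\Gamma H\Gamma^*\longrightarrow\big(mZ^{(m)*}Z^{(m)}\big)^{-1}\quad\text{in distribution.}
\end{equation}
For a row $\gamma$ of $\Gamma$, given $H$, the variable $\gamma H\gamma^*$ has mean $\Tr H$ and second moment at most $3(\Tr H)^2$. By the Paley--Zygmund inequality it is at least $\frac12\Tr H$ with probability at least $1/12$. So (\ref{sk}) with $m=1$ shows that $\Tr H$ is tight. By the Hoffman--Wielandt inequality,
\[
\E_\Gamma\Big\|\theta\Big(\frac1m\Gamma H\Gamma^*\Big)-\theta(H)\Big\|^2
\le\E_\Gamma\Big\|\frac1mH^{1/2}\Gamma^*\Gamma H^{1/2}-H\Big\|_2^2\le\frac{3(\Tr H)^2}{m}.
\]
Let $\pi_m$ be the law of $\theta((mZ^{(m)*}Z^{(m)})^{-1})$, and let $\rm dist$ be the Prokhorov metric for laws on $\ell^2$. We have shown that
\[
\varepsilon_m:=\limsup_{N\to\infty}\,{\rm dist}\big({\rm Law}\,\theta(H),\pi_m\big)\longrightarrow0\qquad(m\to\infty).
\]
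Hence ${\rm dist}(\pi_m,\pi_{m'})\le\varepsilon_m+\varepsilon_{m'}$. So $\pi_m$ converges to a law $\pi$, and the law of $\theta(H)$ converges to $\pi$ as well. By construction $\pi$ depends only on $\F$ and $\nu_1,\dots,\nu_r$. Let $(\theta_i)$ have law $\pi$ and put $\Lambda_i=1/\theta_i$. Then $\Lambda_1>0$ and $\Lambda_i\to\infty$.

To see that $\Lambda_\ell<\infty$, we check that $m$ times the $\ell$-th smallest eigenvalue of $Z^{(m)*}Z^{(m)}$ is tight. For $r=1$ this is known: the $\ell$ smallest eigenvalues of $mZ_1^*Z_1$ converge jointly in distribution, in both the real and the complex case \cite[Thm.~1]{RR}. For general $r$, reduce $Z^{(m)}$ factor by factor, starting from the frame of right singular vectors belonging to the $\ell$ smallest singular values of $Z_1$. The first small matrix has exactly these singular values. By rotation invariance the others are standard Gaussian matrices of fixed size. By (\ref{corner}) and interlacing, the $\ell$-th smallest eigenvalue of $Z^{(m)*}Z^{(m)}$ is at most the squared norm of their product, which is $O_\PP(1/m)$. This proves (\ref{T1}).

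The sum in (\ref{T2}) is a continuous function of $(1/\lambda_i)\in\ell^2$, so it converges in distribution. It is bounded by $C\mathcal N(t)^\ell$ for some $t$, and so is uniformly integrable by Proposition \ref{P10}. This proves (\ref{T2}). Finally, apply (\ref{T2}) to complex Gaussian factors with $s=0$. The theorem of Kuijlaars and Zhang recalled in Section 1 identifies the correlation functions of the $\Lambda_i$ as $\det[K^r_{\rm hard}(x_i,x_j)]$.
\end{proof}

The case $r=1$, $s=0$, $\nu_1=0$, combined with Edelman's Gaussian limit laws \cite{Ed}, gives the following.

\begin{cor}
Let $X$ be an $N\times N$ matrix whose entries are independent copies of a random variable $\xi$ with unit variance and arbitrary mean, and let $s_{\min}$ be its least singular value. For $t\ge0$,
\[
\lim_{N\to\infty}\PP(Ns_{\min}^2>t)=
\begin{cases}
\exp(-t/2-\sqrt t),&\xi\text{ real},\\
\exp(-t),&\xi\text{ complex and not supported on a line}.
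\end{cases}
\]
\end{cor}

\subsection{Discussion}

The means of the matrices $X_j$ play no role in Theorem \ref{T}, but the inverted factors do have to be centred. Take $X_{1,1}=XY^{-1}$, with $X$ a square standard complex Gaussian matrix, and $Y$ another such matrix with $\mu$ added to each entry. Given $Y$, the matrix $T=X_{1,1}^*X_{1,1}$ has density proportional to $\exp(-\Tr Y^*TY)$ on the positive definite matrices. Translating $T$ by a multiple of the identity gives
\[
\PP(\lambda_1>t\,|\,Y)=\exp\big(-t\|Y\|_2^2/N^2\big)\longrightarrow\exp\big(-(1+|\mu|^2)t\big)
\]
in probability. The limit therefore depends on $\mu$.

Complex laws supported on a line cannot all be admitted, because a line through the origin gives the real class. Theorem \ref{T} shows that there is no intermediate class for a fixed centred law: as soon as $|\E\xi^2|<1$ the limit is the complex one. We have not treated products that mix real and complex factors.

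For laws that vary with $N$, the Lindeberg condition familiar from the global density is not sufficient. Let the entries be $\pm p^{-1/2}$ with probability $p/2$ each and zero otherwise, where $p=\sqrt{\log N}/N$. They are $o(\sqrt N)$, yet there is a zero column with probability tending to one. We do not know whether the moment bound in (H2) can be replaced by uniform integrability of $|\xi|^2$; the extra moment is used only to prove (\ref{drift}). Finally, unlike \cite{TV}, our argument gives no rate of convergence.

\end{document}
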